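\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prp}[thm]{Proposition}
\newtheorem{lmm}[thm]{Lemma}
\newtheorem{crl}[thm]{Corollary}
\newtheorem{dfn}[thm]{Definition}

\def\ov{\overline}
\def\wt{\widetilde}
\def\M{\ov{\mathfrak M}}
\def\cM{\ov{\mathcal M}}
\def\T{\mathcal T}
\def\cZ{\mathcal Z}
\def\cL{\mathcal L}
\def\cO{\mathcal O}
\def\G{\mathbb G}
\def\Q{\mathbb Q}
\def\bP{\mathbb P}
\def\K{\mathbf K}
\def\sS{\mathsf S}
\def\fa{\mathfrak a}
\def\fo{\mathfrak o}
\def\I{\mathfrak i}
\def\Si{\Sigma}
\def\Ga{\Gamma}
\def\GW{\textnormal{GW}}
\def\ev{\textnormal{ev}}
\def\vir{\textnormal{vir}}
\def\Aut{\textnormal{Aut}}
\def\Re{\textnormal{Re}\,}
\def\lr#1{\langle#1\rangle}
\def\llrr#1{\langle\!\langle#1\rangle\!\rangle}

\begin{document}

\title{Reduced Gromov-Witten Invariants in All Genera}
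\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
\noindent
For every compact symplectic manifold and every genus, we single out a closed subset of the moduli space of stable maps by linear conditions on derivatives at the nodes of the contracted subcurves, and we construct a virtual fundamental class on it. In genus one, this subset is Zinger's main component. We express the difference between the new class and the standard one as a universal graph sum of tautological classes, valid in all dimensions. For primary insertions, the difference vanishes in real dimension four and is given by Pandharipande's coefficients in real dimension six. This establishes the higher-genus relation predicted by Zinger.
\end{abstract}

\tableofcontents

\section{Introduction}

\subsection{Background and Motivation}

Throughout this paper, $(X,\omega)$ is a compact symplectic manifold of real dimension $2n$, $J$ is an $\omega$-tame almost complex structure, and $A\in H_2(X;\mathbb Z)$ is nonzero. A \textsf{ghost} of a stable map $[\Si,u]$ is a connected component of the union of the irreducible components of $\Si$ on which $u$ is constant. Attaching ghosts to maps of genus less than $g$ produces elements of the moduli space $\M_{g,k}(X,A;J)$, and so curves of lower genus contribute to the genus-$g$ Gromov-Witten invariants. Reduced invariants are meant to discard these contributions.

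Zinger carried this out in genus one. He described a closed subset $\M^0_{1,k}(X,A;J)$ in \cite{Z1} and gave it a virtual fundamental class (VFC) in \cite{Z2}. By \cite[Theorem 1.1]{Z2}, the standard and reduced primary invariants agree if $n=2$, and differ by $(2-\lr{c_1(TX),A})/24$ times the genus-zero invariant if $n=3$. A genus-one formula for all $n$ is in \cite{Z3}. In \cite[Subsection 1.2]{Z2}, Zinger proposed that there should be reduced invariants in every genus, and that for $n=3$ the standard invariants should be combinations of them whose coefficients depend only on the genera and on $\lr{c_1(TX),A}$.

Parts of this picture have since been obtained. Restrictions on the ghosts of limits of maps from smooth curves appear in \cite{Ni,DoW,ES1,RS}. For Fano classes in six-manifolds, the expected relation holds with counts of embedded curves in place of reduced invariants \cite{Z4}. Ekholm and Shende \cite{ES2} construct all-genus reduced invariants of Calabi-Yau threefolds and prove the relation for them. Xu \cite{Xu} defines all-genus reduced invariants of every compact symplectic manifold by stratified perturbations. His construction does not identify a main component, and leaves the relation with the standard invariants conjectural. In algebraic geometry, all-genus reduced invariants of certain GIT quotients are defined in \cite{CMMP}, where the relation is again a conjecture. Nesterov \cite{Ne} compares the standard invariants of projective varieties with those of a different moduli space, that of unramified maps. For threefolds, he finds the same coefficients as in Theorem~\ref{low_thm} below.

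In this paper we construct a main component $\M^0_{g,k}(X,A;J)$ with a VFC for all $(X,\omega)$, $A$, $g$, and $k$, and we compare this class with the standard one in all dimensions. We blow up the loci of maps with ghosts in a global Kuranishi chart and twist the obstruction bundle along the exceptional divisors. An estimate near the ghosts localizes the Euler class of the twisted bundle to the main component; this is done in Section~\ref{main_sec}. Undoing the blowups one at a time gives the comparison formula in Section~\ref{diff_sec}. We evaluate this formula in Section~\ref{low_sec}.

The blowups and the twisting extend the genus-one constructions of \cite{VZ,Z3}, and estimating obstructions by pairing with differentials is the method of \cite{Z1,Z2}. The ordering of components by distance follows \cite{RSW,HN}. Crossing one size of ghost at a time is in the spirit of \cite{Zh,Ne}. The recursion for our coefficients has the form of Bogoliubov's recursion for counterterms, as presented in \cite{CK}.

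\subsection{Standard vs.~Reduced Invariants}
\label{diff_subs}

The space $\M^0_{g,k}(X,A;J)$ and its VFC are described in Subsection~\ref{res_subs}. For a product $\mu=\prod_l\ev_l^*\mu_l$ with $\mu_l\in H^*(X;\Q)$, let $\GW^X_{g,k}(A;\mu)$ and $\GW^{0;X}_{g,k}(A;\mu)$ be its values on the standard and reduced classes. Put
$$\sS(q)=\frac{\sin(q/2)}{q/2}.$$

\begin{thm}
\label{low_thm}
Suppose $(X,\omega)$ is a compact symplectic manifold, $A\neq0$, and $\mu$ is as above. If $\dim_{\mathbb R}X\le4$, then $\GW^X_{g,k}(A;\mu)=\GW^{0;X}_{g,k}(A;\mu)$ for all $g$. If $\dim_{\mathbb R}X=6$, then
$$\sum_{g\ge0}\GW^X_{g,k}(A;\mu)\,q^{2g}
=\sum_{h\ge0}\GW^{0;X}_{h,k}(A;\mu)\,q^{2h}\,\sS(q)^{2h-2+\lr{c_1(TX),A}}.$$
\end{thm}

The coefficient of $q^2$ is the formula of \cite[Theorem 1.1]{Z2}. The higher coefficients give the relations proposed there.\footnote{The sample coefficient $C_2^1$ is printed in \cite{Z2} with the opposite sign.} Theorem~\ref{low_thm} follows from an identity of homology classes, which we now set up.

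A \textsf{ghost graph} $\Ga$ is a connected bipartite graph with \textsf{ghost} and \textsf{effective} vertices. Each vertex $v$ has a genus $g_v$, a set $I_v$ of edges, and a set $M_v$ of marks. The sets $M_v$ partition $\{1,\ldots,k\}$, and $b_1(\Ga)+\sum g_v=g$. The ghost vertices are stable. The effective vertices carry nonzero classes $A_v$ with sum $A$. The graph with a single, effective, vertex is allowed. Let
$$\M_\Ga\subset\prod_{v~\textnormal{effective}}\M_{g_v,I_v\sqcup M_v}(X,A_v;J)
\times\prod_{v~\textnormal{ghost}}\big(\cM_{g_v,I_v\sqcup M_v}\times X\big)$$
be the subspace on which the two points of $X$ assigned to each edge agree. We define $[\M_\Ga]^{\vir}$ by capping the product of the standard VFCs of the first factors and the \emph{ordinary} fundamental classes of the second factors with one diagonal class for each edge. Gluing defines a map $\iota_\Ga\colon\M_\Ga\to\M_{g,k}(X,A;J)$. For an edge $e$, we denote by $\psi_e$ and $\psi_e'$ the cotangent classes at its ghost end and at its other end.

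For $h\ge0$ and finite sets $I\neq\emptyset$ and $M$ with $2h-2+|I|+|M|>0$, we next define
$$\K_{h,I,M}(\tau;a)\in H^*(\cM_{h,I\sqcup M};\Q)\big[\tau_1,\ldots,\tau_n,(a_i)_{i\in I}\big].$$
Consider the stable graphs $\gamma$ of genus $h$ with legs $I\sqcup M$ whose vertices are colored \textsf{ghost} or \textsf{outer}, so that each edge joins vertices of different colors and each outer vertex carries a leg from $I$. Let $\iota_\gamma$ be the gluing map and $I_\gamma\subset I$ the set of legs on outer vertices. For a ghost vertex $v$, let $I_v$ consist of its edges and its legs from $I$, and let $M_v$ consist of its legs from $M$. Put
$$\Lambda_h(y)=y^h-\lambda_1y^{h-1}+\ldots+(-1)^h\lambda_h,\qquad
\Lambda_\gamma(y)=y^{b_1(\gamma)}\prod_{v~\textnormal{outer}}\Lambda_{g_v}(y),$$
where $\lambda_i$ are the Chern classes of the Hodge bundle. Set $a_i(w)=a_i+w$ for $i\in I$ and $a_e(w)=-\psi_e-\psi'_e$ for an edge $e$. Let
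\begin{equation}\label{Phi_e}
\Phi_{h,I,M}(w)=\sum_\gamma\frac1{|\Aut\,\gamma|}\,\iota_{\gamma*}\Bigg(
\frac{\prod_{l=1}^n\Lambda_\gamma(\tau_l+w)}{\prod_{i\in I_\gamma}(a_i+w)}
\prod_{v~\textnormal{ghost}}\K_{g_v,I_v,M_v}\big(\tau+w;a(w)\big)\Bigg),
\end{equation}
expanded as a Laurent series in $w^{-1}$. The graph consisting of one ghost vertex contributes $\K_{h,I,M}(\tau+w;a+w)$. All other terms involve only smaller values of $2h-2+|I|+|M|$. We may thus define $\K_{h,I,M}$ recursively by requiring that \emph{the coefficient of $w^0$ in $\Phi_{h,I,M}(w)$ vanish}.

Replacing $w$ by $w+w'$ has the same effect as adding $w'$ to all $\tau_l$ and $a_i$. The whole polynomial part therefore vanishes:
\begin{equation}\label{decay_e}
\Phi_{h,I,M}(w)=O(w^{-1}).
\end{equation}
The class $\K_{h,I,M}$ is symmetric in the $\tau_l$ and homogeneous of complex degree $nh-|I|$. In particular, it is zero if $h=0$. For a ghost graph $\Ga$, let $\K_\Ga\in H^*(\M_\Ga;\Q)$ be the product of the classes $\K_{g_v,I_v,M_v}$ over its ghost vertices. Here $\tau$ is replaced by the Chern roots of $TX$ on the corresponding factor $X$, and $a_e=-\psi_e-\psi_e'$.

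\begin{thm}
\label{diff_thm}
For every compact symplectic manifold $(X,\omega)$, $A\neq0$, and $g,k\ge0$,
$$\big[\M^0_{g,k}(X,A;J)\big]^{\vir}=\sum_\Ga\frac1{|\Aut\,\Ga|}\,
\iota_{\Ga*}\big(\K_\Ga\cap[\M_\Ga]^{\vir}\big)$$
in the rational homology of $\M_{g,k}(X,A;J)$.
\end{thm}

The sum is finite by Gromov compactness, and the one-vertex graph contributes the standard VFC. In Subsection~\ref{g1_subs}, we check that for $g=1$ and primary insertions this is the formula of \cite[Theorem 1A]{Z3}, in every dimension.

\subsection{Global Charts}
\label{chart_subs}

We use the global Kuranishi charts of \cite{AMS,HS} to define the standard VFC. Cohomology is \v Cech cohomology with rational coefficients, and the homology of a compact space is its dual. A \textsf{chart} for $\M=\M_{g,k}(X,A;J)$ consists of the following data.
\begin{enumerate}
\item[(C1)] A compact Lie group $\G$ acting on a complex orbifold $B$ and on an everywhere versal family $(\Si_b)_{b\in B}$ of marked nodal curves.
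\item[(C2)] A Hermitian $\G$-bundle $V\to B$ and a smooth equivariant family of complex-linear maps $\nu$ from $V_b$ to the sections of $\Lambda^{0,1}T^*\Si_b\otimes TX$ over $\Si_b\times X$ vanishing near the nodes.
\item[(C3)] An invariant open subset $\T$ of the space of triples $(b,u,\xi)$ with $u\colon\Si_b\to X$ of degree $A$, $\xi\in V_b$, and
$$\bar\partial_Ju+\nu(\xi)=0,$$
on which the linearization of this equation in $(u,\xi)$ is onto. Put $\cZ=\xi^{-1}(0)\subset\T$.
\item[(C4)] A continuous equivariant section $\sigma$ of a real vector bundle $W\to\T$ such that $Z=\cZ\cap\sigma^{-1}(0)$ satisfies $Z/\G=\M$. For each stable map $(\Si,u)$, the pairs $(b,\Si_b\cong\Si)$ with $(b,u,0)\in\T$ form a manifold. On it, $\sigma$ vanishes along exactly one orbit, which is free, and has local degree one transversally to this orbit.
\end{enumerate}

We quote two facts. First, charts exist. One can take $B$ and $\sigma$ from the framed curves of \cite{HS}, and $\nu$ from a finite-dimensional approximation scheme as in \cite[Section 4]{AMS}. Second, by the gluing theorem \cite{AMS,Sw}, $\T$ is a canonically oriented topological orbifold and $\T\to B$ is a topological submersion. It has a fiberwise $C^1$-structure in which $\xi$ and the evaluation maps are $C^1$. Convergence in $\T$ is Gromov convergence, and in particular is smooth away from the nodes. The second fact also holds with parameters.

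We shrink $\T$ around $Z$ whenever convenient. The standard VFC is the cap product of $[\T/\G]$ with the Euler class of $V\oplus W$ localized to $Z/\G$ by $(\xi,\sigma)$.

We will use the following procedure for comparing two charts. The triples $(b_1,b_2,\Si_{b_1}\cong\Si_{b_2})$ form the base of a third chart, with group $\G_1\times\G_2$ and perturbation $\nu_1(\xi_1)+\nu_2(\xi_2)$. Its section $\sigma$ is any extension of $(\sigma_1,\sigma_2)$ from $\cZ$. Scaling $\nu_2$ to zero is a homotopy of charts that leaves $\cZ$ unchanged. At the end, $V_2$ splits off as a factor, and what remains submerses onto $\T_1$. By (C4), the Euler class of $\sigma_2$ integrates to $1$ over the fibers modulo $\G_2$. Thus, the third chart gives the same class as the first, and by symmetry as the second.

If $\nu$ is chosen to vanish near the marked points as well, the universal curve over a chart is a chart for $\M_{g,k+1}(X,A;J)$. The string, dilaton, and divisor equations follow as usual; see also \cite{Hi}.

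\subsection{Main Results}
\label{res_subs}

Let $[\Si,u]$ be a stable map. A \textsf{smoothing} of $\Si$ is a holomorphic family of curves over a disk, with coordinate $s$, whose central fiber is $\Si$ and whose other fibers are smooth. Near a node $e$ it has the form $zz'=s^{\ell(e)}$, and we give the edge $e$ of the dual graph length $\ell(e)$. Let $\rho(v)$ be the distance from the component $\Si_v$ to the set of components on which $u$ is not constant.

A holomorphic family $\eta$ of differentials on the smooth fibers is \textsf{tempered} if $s^{\rho(v)}\eta$ extends holomorphically over the complement of the nodes in $\Si_v$, for every $v$. Let $e$ be an element of the set $\partial G$ of nodes at which a ghost $G$ meets the rest of $\Si$. We will see that the limit of $\eta$ on the non-contracted branch at $e$ has the form $(c\,z^{-2}+O(z^{-1}))dz$. The tangent vector $c_e(\eta)=c\,\partial_z$ does not depend on the coordinate $z$.

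\begin{dfn}
\label{main_dfn}
The \textsf{main component} $\M^0_{g,k}(X,A;J)$ consists of the stable maps $[\Si,u]$ for which $\Si$ has a smoothing such that
$$\sum_{e\in\partial G}du\big(c_e(\eta)\big)=0\in T_{u(G)}X$$
for every ghost $G$ and every tempered $\eta$.
\end{dfn}

\begin{thm}
\label{main_thm}
For every compact symplectic manifold $(X,\omega)$, tame $J$, $A\neq0$, and $g,k\ge0$, the subspace $\M^0_{g,k}(X,A;J)$ is compact and has the following properties.
\begin{enumerate}
\item[(1)] It contains the open set of maps without ghosts of positive genus.
\item[(2)] If $[\Si,u]$ belongs to it, then for every ghost $G$ of positive genus the derivatives of $u$ at the nodes in $\partial G$ are linearly dependent over $\mathbb C$. If $g=1$, the converse also holds.
\item[(3)] It carries a rational homology class $[\M^0_{g,k}(X,A;J)]^{\vir}$ of the expected dimension, constructed from a chart but independent of it. This class and the standard VFC have the same restriction to the open set in (1).
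\end{enumerate}
\end{thm}

By (2), Definition~\ref{main_dfn} agrees with that of \cite{Z1} in genus one. The right-hand side in Theorem~\ref{diff_thm} is built from standard GW-classes, which gives the following.

\begin{crl}
The values of $[\M^0_{g,k}(X,A;J)]^{\vir}$ on products of evaluation and cotangent classes depend only on the deformation class of $\omega$.
\end{crl}

{\it Remark 1:} One might hope to use the closure of the space of maps from smooth curves, at least when that space is regular. We show in Subsection~\ref{P3_subs} that this is incompatible with the formula of Theorem~\ref{low_thm}, already for genus-three quintics in $\bP^3$.

{\it Remark 2:} For $g\ge2$, we do not claim that our main component is the smallest possible. It involves only first derivatives, unlike the genus-two compactification of \cite{Ni}. We expect our invariants to agree with those of \cite{Xu}, but do not prove this. Our comparisons with \cite{Z2,Z3,CMMP} are comparisons of formulas; they presume the usual identification of the different constructions of the standard invariants.

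\section{Proof of Theorem~\ref{main_thm}}
\label{main_sec}

\subsection{Notation: Blowups}
\label{blowup_subs}

Fix a chart. Locally, $\T$ is the product of an open subset of $B$ with a Euclidean space. All blowups below take place in the first factor, and a holomorphic function means one pulled back from that factor. Near each node $e$ of a fiber, the family of curves is given by $zz'=t_e$. The functions $t_e$ are part of a coordinate system.

A \textsf{ghost subcurve} of the domain $\Si$ of a point of $\T$ is a union $G$ of components of degree zero such that every connected component of the closure of $\Si-G$ has nonzero degree. It may be empty or disconnected. We write $\partial G$ for the set of nodes at which it meets the rest of $\Si$. Its \textsf{size} $|G|$ is the degree on $G$ of the dualizing sheaf of $\Si$ twisted by the marked points. Every component contributes positively to the size. Cutting $\Si$ along $\partial G$ determines a ghost graph $\Ga$, and we put $|\Ga|=|G|$.

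Let $m^*$ bound all the sizes that occur. We construct blowups
$$\wt\T=\T^0\to\T^1\to\ldots\to\T^{m^*}=\T,$$
and denote by $D_m$ the exceptional divisor of $\T^{m-1}\to\T^m$ and its preimages. Each point $x\in\T^m$ will have an \textsf{active} ghost subcurve $G_x$ of size at most $m$. There will be holomorphic functions $t_e^m$ near $x$, vanishing at $x$ and indexed by the nodes lying on $G_x$, with the following properties.
\begin{enumerate}
\item[(B1)] The function $t_e^m$ divides $t_e$, and equals $t_e$ if $e\notin\partial G_x$. These functions and the equations of the divisors $D_j$ through $x$, with $j>m$, are part of a coordinate system.
\item[(B2)] For $x'$ near $x$, the curve $G_{x'}$ is formed from the components of $G_x$ that cannot be joined to a component outside of $G_x$ by a chain of nodes with $t_e^m(x')\neq0$.
\end{enumerate}
On $\T$, let $G_x$ be the union of all components of degree zero and $t_e^{m^*}=t_e$. Suppose $\T^m$ has been constructed. The locus $\{|G_x|=m\}$ is closed and is locally given by $t_e^m=0$ for $e\in\partial G_x$. Let $\T^{m-1}$ be the blowup along it, and let $\delta$ be an equation of $D_m$ near a point $\hat x$ over $x$. Put $t_e^{m-1}=t_e^m/\delta$ if $e\in\partial G_x$, and $t_e^{m-1}=t_e^m$ otherwise. We obtain $G_{\hat x}$ from $G_x$ by deleting the components that carry a node $e\in\partial G_x$ with $t_e^{m-1}(\hat x)\neq0$. At least one component is deleted. Properties (B1) and (B2) follow in the usual coordinates on a blowup.

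For $|\Ga|\le m$, let $Y^m_\Ga$ be the space of pairs $(x,G)$, where $x\in\T^m$ and $G\subset G_x$ is a ghost subcurve, together with an identification of its graph with $\Ga$. By (B1) and (B2), $Y_\Ga^m\to\T^m$ is a proper immersion, given locally by $t_e^m=0$ for $e\in\partial G$. Its normal bundle is accordingly a sum of line bundles $N^m_e$. The center of the blowup of $\T^m$ is the union of the spaces $Y^m_\Ga/\Aut\,\Ga$ with $|\Ga|=m$. If $|\Ga|<m$, then $Y^{m-1}_\Ga$ is the blowup of $Y^m_\Ga$ along the preimage of the center.

Now fix $x_0\in\wt\T$. The exceptional divisors through $x_0$ correspond to a chain $G_1\supset\ldots\supset G_l$ of ghost subcurves, in which $G_1$ is the union of all components of degree zero. Let $\delta_1,\ldots,\delta_l$ be their equations, $\phi_j=\delta_1\cdots\delta_j$, and $\phi_0=1$. The \textsf{level} of a component $\Si_v$ is the number $j$ of the curves $G_i$ containing it, and we write $\phi_v=\phi_j$. By construction, $t_e$ is divisible by the product of the $\delta_j$ with $e\in\partial G_j$. Each component of positive level has a node to a component of smaller level for which the quotient is a unit. Thus,
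\begin{equation}\label{tri_e}
\phi_{v'}~\hbox{divides}~t_e\phi_v\qquad\hbox{whenever $e$ joins $\Si_v$ and $\Si_{v'}$},
\end{equation}
and $\phi_v$ generates the ideal of the products $\prod t_e$ along paths from $\Si_v$ to components of nonzero degree.

We take the \textsf{necks} to be the sets $|z|,|z'|\le1$, with the coordinates scaled so that $\nu$ vanishes on them. Removing the sets $|z|,|z'|<1/2$ from a fiber near $x_0$ leaves a \textsf{thick part} $U_v$ for each $v$. Norms on the necks are taken in the cylindrical metric. Let $\wt\cZ\subset\wt\T$ be the preimage of $\cZ$.

\subsection{Tempered Differentials}

For a subcurve $H$ of the domain $\Si$ of $x_0$, let $\Omega(H)$ be the space of sections of its dualizing sheaf. We view it as a subspace of $\Omega(\Si)$ by extending by zero. Choose $A$-cycles on the normalization of each component, and add to them the boundary circles of all $U_v$. The periods over these cycles trivialize the Hodge bundle near $x_0$. We extend each $\eta\in\Omega(\Si)$ to nearby fibers with constant periods.

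\begin{lmm}
\label{path_lmm}
If $\eta\in\Omega(H)$, then on $U_v$ the extension of $\eta$ lies in the ideal generated by the products $\prod t_e$ along paths from $H$ to $\Si_v$.
\end{lmm}

\begin{proof}
Let $H'\supset H$ be a subcurve not containing $\Si_v$. Consider a fiber with $t_e=0$ for all $e\in\partial H'$. The form $\eta$ has no residues at these nodes and has zero periods on the complement of $H'$. Hence it vanishes there. Every monomial in the expansion of $\eta|_{U_v}$ in the variables $t_e$ therefore contains a variable from each cut separating $H$ from $\Si_v$. Such a set of edges contains a path.
\end{proof}

We call a meromorphic section $\eta$ of the Hodge bundle near $x_0$ \textsf{tempered} if $\phi_v\eta$ is holomorphic on $U_v$ for all $v$. Such a section is also tempered at all nearby points. Choose a basis $\{\eta_\beta\}$ of $\Omega(\Si)$ adapted to the filtration by the spaces $\Omega(G_j)$. Let $j(\beta)$ be the largest $j$ with $\eta_\beta\in\Omega(G_j)$, where $G_0=\Si$. We choose each $\eta_\beta$ to be supported on one connected component of $G_{j(\beta)}$.

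\begin{lmm}
\label{frame_lmm}
The sections $\eta_\beta/\phi_{j(\beta)}$ form a basis of the module of tempered sections. If $j(\beta)>0$, then $\eta_\beta/\phi_{j(\beta)}$ is holomorphic on the thick parts outside of the connected component of $G_1$ supporting $\eta_\beta$.
\end{lmm}

\begin{proof}
These sections are tempered by Lemma~\ref{path_lmm} and \eqref{tri_e}. The last claim holds because a path leaving a connected component of $G_1$ meets a component of level zero. Suppose $\sum f_\beta\eta_\beta$ is tempered. The space $\Omega(G_{j+1})$ is the annihilator of the chosen cycles lying in the thick parts of level at most $j$. So $f_\beta$ is a constant linear combination of periods over cycles in thick parts of level at most $j(\beta)$. Thus $\phi_{j(\beta)}f_\beta$ is holomorphic.
\end{proof}

On a neck, a differential has expansions
\begin{equation}\label{laurent_e}
\eta=\sum_ib_iz^i\frac{dz}z=\sum_ib_i'z'^{\,i}\frac{dz'}{z'},\qquad b_{-i}=-t_e^ib_i'.
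\end{equation}
By \eqref{tri_e} and \eqref{laurent_e}, a tempered section has at most double poles on the components of level zero. The vectors $c_e(\eta)$ are thus defined for $e\in\partial G_1$. For $x\in\wt\cZ$, a tempered section $\eta$ near $x$, and a smooth $(1,0)$-form $\theta$ on $X$, put
$$\fa_x(\eta,\theta)=-2\pi\I\sum_{e\in\partial G_1}\theta\big(du(c_e(\eta))\big).$$

\begin{lmm}
\label{set_lmm}
A stable map lies in $\M^0_{g,k}(X,A;J)$ if and only if it is the image of a point $x\in\wt\cZ$ over $Z$ with $\fa_x=0$. Statements (1) and (2) of Theorem~\ref{main_thm} hold.
\end{lmm}

\begin{proof}
A smoothing is induced by an arc in $B$, which lifts to the blowup. Every point of the blowup is the center of such a lift. Along the lift, $\phi_v$ vanishes to order $\rho(v)$. The proof of Lemma~\ref{frame_lmm} shows that the sections $\eta_\beta/\phi_{j(\beta)}$ generate the tempered differentials of the smoothing. Each of them has double poles at the nodes of at most one ghost. This gives the first claim. If all ghosts have genus zero, then $j(\beta)=0$ for all $\beta$ and there are no double poles. This gives (1).

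Fix a smoothing and a ghost $G$ of positive genus. Cutting $G$ at its separating nodes leaves smooth rational curves and blocks of positive genus. The dualizing sheaf of each block has no base points \cite{Ca}. Let $H$ be a block nearest to the non-contracted components, at distance $\rho$. Let $e_1,\Si_1,e_2,\ldots,\Si_{p-1},e_p$ be a shortest path from $H$ to them. The curves $\Si_i$ are rational, and $e_1,\ldots,e_{p-1}$ separate $G$. Choose $\eta\in\Omega(H)$ which is nonzero at $e_1$.

By Lemma~\ref{path_lmm}, $s^{-\rho}\eta$ is tempered, and $s^{-\textnormal{dist}(H,v)}\eta$ has a limit $\eta_v$ on each $\Si_v$. For $\Si_v\not\subset H$, this limit has no residues. By \eqref{laurent_e}, it can have a pole only at the last node of a shortest path from $H$ to $\Si_v$. That pole is at most double, and its leading coefficient is minus the value of the limit on the other branch. The shortest path from $H$ to $\Si_i$ is unique, since a path leaving $G$ has length at least $\rho$. By induction, the limit on each $\Si_i$ has a single pole, of order exactly two, and hence no zeros. Thus $c_{e_p}(s^{-\rho}\eta)\neq0$, and Definition~\ref{main_dfn} gives a linear dependence.

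If $g=1$, then $s^{-\rho}\eta$ generates the tempered differentials and $\eta$ has no zeros on $H$. Each $e\in\partial G$ is the last node of a unique path from $H$. By the same argument, $c_e(s^{-\rho}\eta)$ is a fixed nonzero vector times the value at $s=0$ of the product $s^{-\rho}\prod t_{e'}$ along this path. The factor $t_e$ occurs in no other such product. Every nonzero tuple $(c_e)_{e\in\partial G}$ therefore arises from some smoothing, which proves the converse.
\end{proof}

\subsection{Outline of the Proof}

For $x=(b,u,\xi)$, $\eta\in\Omega(\Si_b)$, and a $(1,0)$-form $\theta$ on $X$, define a linear functional on $V_b$ by
$$\ell_{\eta,\theta}(\xi')=\int_{\Si_b}\theta\big(\nu(\xi')\big)\wedge\eta,$$
where the integrand is evaluated along $u$. The analytic input is the following proposition.

\begin{prp}
\label{est_prp}
Let $x_0\in\wt\cZ$, let $\eta$ be a tempered section near $x_0$, and let $\theta$ be a $(1,0)$-form on $X$.
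\begin{enumerate}
\item[(1)] If $f$ is a holomorphic function with $f(x_0)=0$ and $f\eta$ is holomorphic, then
$$\ell_{f\eta,\theta}(\xi)=f\,\fa_{x_0}(\eta,\theta)+o\big(|f|+|\xi|\big)\qquad\hbox{as}\quad x\to x_0~\hbox{in}~\wt\T.$$
\item[(2)] The function $x\mapsto\fa_x(\eta,\theta)$ on $\wt\cZ$ is continuous at $x_0$.
\end{enumerate}
\end{prp}

Thus, up to a small error, the components of $\xi$ detected by a ghost can be divided by the equations of the exceptional divisors, and the quotient restricts to $\fa$ on $\wt\cZ$. We prove the proposition in Subsection~\ref{est_subs}. In Subsection~\ref{twist_subs}, we build the bundle in which the quotient takes values. In Subsection~\ref{class_subs}, we remove the error and obtain a section whose zero set is $\{\fa=0\}$.

\subsection{Proof of Proposition~\ref{est_prp}}
\label{est_subs}

Below, $C$ denotes constants independent of $x$ near $x_0$. Let $d_v=\sup_{U_v}|du|$ and $r_v=|\phi_v|+|\xi|$. By \eqref{tri_e},
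\begin{equation}\label{tri2_e}
r_v|t_e|\le Cr_{v'}\qquad\hbox{whenever $e$ joins $\Si_v$ and $\Si_{v'}$}.
\end{equation}

\begin{lmm}
\label{grad_lmm}
If the necks are small enough and $x$ is close to $x_0$, then $d_v\le Cr_v$ for all $v$. On a neck joining $U_v$ to $U_{v'}$,
\begin{equation}\label{neck_e}
|du|\le C\big(d_v|z|+d_{v'}|z'|\big).
\end{equation}
\end{lmm}

\begin{proof}
We can assume that $u$ is $J$-holomorphic, with small energy and small image, on a slightly longer neck. Suppose first that $t_e\ne0$. By \cite[Section 4.7]{McSa}, $|du|\le\epsilon(|z|^{1/2}+|z'|^{1/2})$, with $\epsilon$ as small as we wish. In coordinates on $X$, let $\dot u$ be the derivative of $u$ in the angular direction. Differentiate the Cauchy-Riemann equation and conjugate $J(u)$ to a constant. This gives an equation $\bar\partial\dot u=\mathcal A\dot u$ in the new frame, with $|\mathcal A|\le C|du|$, and we may take $\mathcal A$ complex-linear.

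The Cauchy kernel of the cylinder is locally integrable and is bounded away from the diagonal. Since $\mathcal A$ is small in $L^1\cap L^\infty$, iteration solves $\bar\partial\Psi=\mathcal A\Psi$ with $\Psi$ uniformly close to the identity. Hence $\dot u$ is a holomorphic function $F$ times a matrix close to the identity. By the Laurent expansion,
$$F=F_0+O\big(d_v|z|+d_{v'}|z'|\big)$$
with $F_0$ constant. Since $\dot u$ has mean zero on every circle, $|F_0|$ is at most a small multiple of $\sup|F|$ on that circle. This gives \eqref{neck_e}. The case $t_e=0$ follows by continuity.

If $r_v=0$, then $U_v$ lies in a contracted component and $d_v=0$; we read $0/0$ as $0$. Suppose that $\max_vd_v/r_v\to\infty$ along a sequence $x\to x_0$. Pass to a subsequence on which all ratios of these quantities, and of the $r_v$, converge in $[0,\infty]$. Among the $v$ for which $d_v/r_v$ is comparable to the maximum, choose one for which $r_v$ has the largest order of magnitude. This component has positive level, so $d_v\to0$.

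For each node $e$ from $\Si_v$ to $\Si_{v'}$, we claim that $d_{v'}|t_e|/d_v\to0$. If $d_{v'}/r_{v'}$ is comparable to the maximum, then $d_{v'}\le Cd_v$ by the choice of $v$. Otherwise, the claim follows from \eqref{tri2_e}. Also $|\xi|/d_v\to0$. By \eqref{neck_e} and elliptic regularity, a subsequence of the maps $(u-\textnormal{const})/d_v$ converges in $C^1$ away from the nodes to a bounded holomorphic function on $\Si_v$. This function is constant. On the other hand, its derivative has supremum $1$ on $U_v$, which is a contradiction.
\end{proof}

We now prove (1). By continuity, it is enough to consider points $x$ with smooth domains. Put
$$\eta'=f\eta,\qquad E=|f|+|\xi|,\qquad n_v=\min\big(1,|f/\phi_v|\big).$$
Then $|\eta'|\le Cn_v$ on $U_v$ and $r_vn_v\le E$. On a neck, let $r=r_v|z|+r_{v'}|z'|$. By \eqref{laurent_e} and \eqref{tri2_e},
\begin{equation}\label{prod_e}
|\eta'|\le C\big(n_v|z|+n_{v'}|z'|+\min(n_v,n_{v'})\big),\qquad r|\eta'|\le CE.
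\end{equation}

Since $\theta$ has type $(1,0)$, we have $\ell_{\eta',\theta}(\xi)=-\int u^*\theta\wedge\eta'$. For a ghost $G$ of $x_0$ and a small $R>0$, let $U(G)$ be the part of the domain of $x$ around $G$ that is bounded by the circles $|z|=R$ on the non-contracted sides of the nodes in $\partial G$. Outside of these sets, the integrand is supported on thick parts of level zero. It contributes $O(|f||\xi|)=o(E)$ there.

Choose coordinates on $X$ centered at the image of $G$. Write $\theta=d\chi+\theta'$, where $\chi$ is linear and $\theta'(0)=0$. By Stokes' theorem,
\begin{equation}\label{stokes_e}
\int_{U(G)}u^*d\chi\wedge\eta'=f\sum_{e\in\partial G}\oint_{|z|=R}\chi(u)\,\eta
=f\bigg(2\pi\I\sum_{e\in\partial G}\theta\big(du_0(c_e(\eta))\big)+O(R)+o(1)\bigg),
\end{equation}
where $u_0$ is the map at $x_0$. It remains to bound the integral of $u^*\theta'\wedge\eta'$. On the thick parts in $U(G)$, we have $\theta'=o(1)$ and $|du||\eta'|\le CE$. They contribute $o(E)$.

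On the part of a neck in $U(G)$, let $y$ be the image of a point at which $r$ is smallest. Since $r$ is a sum of two exponentials in the cylindrical coordinate, Lemma~\ref{grad_lmm} gives $|u-y|\le Cr$. Write $\theta'=\theta'_y+O(|u-y|)$, where $\theta'_y$ has constant coefficients. The integral of $u^*\theta_y'\wedge\eta'$ is the boundary integral of $\theta'_y(u-y)\eta'$. By \eqref{prod_e}, it is at most $C|\theta'_y|E$. The remainder is at most $C\int r^2|\eta'|\le CE\int r$. Both $|\theta'_y|$ and $\int r$ are $O(R)+o(1)$. Letting $x\to x_0$ and then $R\to0$ proves (1).

For (2), let $x\to x_0$ in $\wt\cZ$. We repeat the computation with $f=1$, $\xi=0$, and $n_v=1/|\phi_v|$. We integrate only over the part of $U(G)$ lying in the non-contracted components of the domain of $x$. There $\phi_v\neq0$ and $u^*\theta\wedge\eta=0$. The only new feature is that some necks are now punctured disks. On such a disk $|du|\le Cr_v|z|$ and $|\eta|\le Cn_v/|z|$, so the same bounds hold with $y$ the image of the puncture.

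In \eqref{stokes_e}, each puncture adds the boundary term
$$-2\pi\I\Big(\chi(y)\,\textnormal{Res}\,\eta+\theta\big(du(c_e(\eta))\big)\Big)+o(1).$$
At a node between non-contracted components, there are no double poles and the two residues cancel. The residues at the nodes of one ghost of $x$ add up to zero, because the corresponding circles bound in the nearby smooth fibers; the point $y$ is the same for all of them. Summing over $G$, we obtain $\fa_x(\eta,\theta)-\fa_{x_0}(\eta,\theta)=O(R)+o(1)$. This proves (2).

\subsection{Twisted Obstruction Bundles}
\label{twist_subs}

Let $G$ be a ghost subcurve at a point of $\cZ$. Restricting $\nu$ to $G$ defines a map $V\to H^1(G;u^*TX)$. It is onto by (C3). Let $Q_G\subset V$ be the orthogonal complement of its kernel, so that
\begin{equation}\label{Q_e}
Q_G\cong H^1(G;u^*TX).
\end{equation}
By Serre duality, the functionals $\ell_{\eta,\theta}$ with $\eta\in\Omega(G)$ span the annihilator of $Q_G^\perp$. If $G'\subset G$, then $Q_{G'}\subset Q_G$. We write $Q_G\ominus Q_{G'}$ for the orthogonal complement.

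\begin{lmm}
\label{ext_lmm}
Let $V$ be a Hermitian bundle over a metrizable space, and let $Q_i\subset V|_{S_i}$ be finitely many subbundles over closed subsets. Suppose $Q_i\supset Q_j$ on $S_i\cap S_j$ whenever $i<j$. Then the $Q_i$ extend to closed neighborhoods of the $S_i$, with the same inclusions. This also holds equivariantly for a compact group.
\end{lmm}

\begin{proof}
It is enough to enlarge one set $S_j$ at a time. At each point, consider the self-adjoint operators that equal $1$ on $Q_i$ for $i\ge j$ and $0$ on $Q_i^\perp$ for $i\le j$, whenever $Q_i$ is defined at that point. They form a nonempty affine space. Since the sets $S_i$ are closed, this space depends lower semicontinuously on the point. Michael's theorem \cite{Mi} gives a continuous selection, which we average over the group. Near $S_j$, its spectrum is close to $\{0,1\}$. The spectral subspace near $1$ is the required extension.
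\end{proof}

Fix $m$ and $\Ga$ with $|\Ga|\le m$. Over the preimage of $\cZ$ in $Y^m_\Ga$, we have the subbundle $Q_G$. Over its intersection with each $D_j$, $j>m$, we also have the subbundle of the ghost subcurve corresponding to $D_j$. These subbundles are nested. We extend them by Lemma~\ref{ext_lmm} and shrink $\T$.

Consider a point of $Y^m_\Ga$ lying on exactly $l$ exceptional divisors, with equations $\delta_1,\ldots,\delta_l$ and subbundles $Q_1\supset\ldots\supset Q_l$. Put $Q_0=V$, $Q_{l+1}=Q_G$, and $\phi_j=\delta_1\cdots\delta_j$. Near this point, define
\begin{equation}\label{twist_e}
V^m_\Ga=\bigoplus_{j=0}^l\,(Q_j\ominus Q_{j+1})\otimes(\phi_j),
\end{equation}
where $(\phi_j)\subset\cO$ is the ideal generated by $\phi_j$, viewed as a line bundle. These descriptions patch together to a bundle over $Y^m_\Ga$ with a homomorphism $\pi\colon V^m_\Ga\to V$. We call an equivariant section $\zeta$ of $V^m_\Ga$ \textsf{positive} if $\Re\lr{\pi\zeta,\xi}>0$ wherever $\xi\neq0$.

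\begin{lmm}
\label{pos_lmm}
After $\T$ is shrunk, positive sections exist.
\end{lmm}

\begin{proof}
We take $\zeta=\pi^*\xi$ for some invariant metric. The image of $\pi$ at a point is $Q_{G'}^\perp$ for a ghost subcurve $G'$ of its domain. It is thus enough to show that the projection of $\xi$ to $Q_{G'}$ is $o(|\xi|)$ along any sequence of pairs $(x,G')$ converging to a pair over $\cZ$. After passing to a subsequence, lift it to a convergent sequence in $\wt\T$. Let $\eta$ be a differential on the limit of $G'$, and let $\Si_v$ be a component of this limit of smallest level. By Lemma~\ref{path_lmm}, $\eta/\phi_v$ is tempered. Since $\phi_v$ vanishes along the sequence, Proposition~\ref{est_prp}(1) gives $\ell_{\eta,\theta}(\xi)=o(|\xi|)$.
\end{proof}

Let $Z^m_\Ga\subset Y^m_\Ga$ be the preimage of $Z$. A positive section and $\sigma$ localize the Euler class of $V^m_\Ga\oplus W$ and so define a class
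$$[\Ga]_m\in H_*(Z^m_\Ga/\G).$$
Positivity is a convex condition. Any two systems of extensions are homotopic, by Lemma~\ref{ext_lmm} applied over $Y^m_\Ga\times[0,1]$. Hence $[\Ga]_m$ depends on neither choice.

\subsection{The Reduced Class}
\label{class_subs}

Let $\wt V\to\wt\T$ be the bundle \eqref{twist_e} for $m=0$ and the one-vertex graph. Suppose $x\in\wt\cZ$ and $\fa_x\neq0$. Let $j\ge1$ be the smallest of the numbers $j(\beta)$ for which $\fa_x(\eta_\beta/\phi_{j(\beta)},\cdot)\neq0$. There is a unique vector $\fo_x\in Q_j$ such that
\begin{equation}\label{o_e}
\ell_{\phi_j\eta,\theta}(\fo_x)=\fa_x(\eta,\theta)
\end{equation}
for all $\theta$ and all tempered $\eta$ with $\phi_j\eta$ holomorphic. Indeed, such $\eta$ are generated by the sections $\eta_\beta/\phi_{\min(j,j(\beta))}$. If $j(\beta)<j$, both sides of \eqref{o_e} vanish. If $j(\beta)\ge j$, both sides depend only on the value of $\theta$ at the image of the ghost supporting $\eta_\beta$, by Lemma~\ref{frame_lmm}. These equations then determine $\fo_x$ by \eqref{Q_e}. The right-hand side is zero if $j(\beta)>j$. Thus $\fo_x$ is a nonzero element of $Q_j\ominus Q_{j+1}$.

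We call an equivariant section $\zeta$ of $\wt V$ \textsf{admissible} if
\begin{enumerate}
\item[(A1)] $|\pi\zeta-\xi|\le\frac12|\xi|$ everywhere;
\item[(A2)] at each $x\in\wt\cZ$, $\zeta(x)=0$ if $\fa_x=0$, and $\Re\lr{\zeta_j(x),\fo_x}>0$ otherwise.
\end{enumerate}
Here $\zeta_j\otimes\phi_j$ is the $j$th component of $\zeta$ in \eqref{twist_e}. Condition (A2) does not depend on the generator $\phi_j$. An admissible section is positive, and its zero set is exactly $\{x\in\wt\cZ:\fa_x=0\}$.

\begin{prp}
\label{adm_prp}
After $\T$ is shrunk, admissible sections exist.
\end{prp}

\begin{proof}
Both conditions are convex. By partitions of unity and averaging, it is enough to work near one point $x_0\in\wt\cZ$. Choose unitary frames of the bundles $Q_j\ominus Q_{j+1}$ with $j\ge1$. Denote their elements by $f_\alpha$ and the corresponding functions $\phi_j$ by $\phi_\alpha$. At $x_0$, the functional $\lr{\cdot,f_\alpha}$ is a sum of functionals $\ell_{\eta,\theta}$ with $\eta\in\Omega(G_j)$. Let $\ell_\alpha$ be the same sum near $x_0$. Let $a_\alpha$ be the corresponding sum of the functions $\fa_x(\eta/\phi_\alpha,\theta)$. It is continuous on $\wt\cZ$ by Proposition~\ref{est_prp}(2), and it vanishes where $\phi_\alpha\neq0$. We extend it continuously to a neighborhood of $x_0$.

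Fix a small $\epsilon>0$. Where $\phi_\alpha\neq0$, let $\hat a_\alpha$ be the point nearest to $a_\alpha$ in the disk
$$\big\{a\in\mathbb C:|\ell_\alpha(\xi)-\phi_\alpha a|\le\epsilon|\xi|\big\}.$$
Where $\phi_\alpha=0$, let $\hat a_\alpha=a_\alpha$. We check continuity along $\phi_\alpha=0$. By Proposition~\ref{est_prp}(1), $|\ell_\alpha(\xi)|\le\epsilon|\xi|/2$ on this set near $x_0$. So $\hat a_\alpha=a_\alpha$ near its points with $\xi\neq0$. As we approach one of its points with $\xi=0$, the same proposition gives
$$|\hat a_\alpha-a_\alpha|=\frac{\max\big(0,|\ell_\alpha(\xi)-\phi_\alpha a_\alpha|-\epsilon|\xi|\big)}{|\phi_\alpha|}\to0.$$
Thus $\hat a_\alpha$ is continuous, equals $a_\alpha$ on $\wt\cZ$, and satisfies $|\ell_\alpha(\xi)-\phi_\alpha\hat a_\alpha|\le\epsilon|\xi|$. Put
$$\zeta=\textnormal{pr}_{Q_1^\perp}\xi+\sum_\alpha\hat a_\alpha\,f_\alpha\otimes\phi_\alpha.$$
Since $\ell_\alpha$ is close to $\lr{\cdot,f_\alpha}$, this section satisfies (A1) near $x_0$.

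Let $x\in\wt\cZ$ be close to $x_0$. If $\fa_x=0$, then $\zeta(x)=0$. Otherwise, let $\phi$ be the generator used in \eqref{o_e} at $x$. The summand containing $\fo_x$ is spanned by those $f_\alpha$ for which $\phi_\alpha/\phi$ is a unit at $x$. The corresponding component of $\zeta(x)$ has coordinates $(\phi_\alpha/\phi)a_\alpha(x)$. By \eqref{o_e}, these numbers equal $\ell_\alpha(\fo_x)$. Since $\ell_\alpha$ is close to $\lr{\cdot,f_\alpha}$, this component differs from $\fo_x$ by less than $|\fo_x|$. This gives (A2).
\end{proof}

We can now finish the proof of Theorem~\ref{main_thm}. Let $\zeta$ be admissible. The zero set of $(\zeta,\sigma)$ is compact. By Lemma~\ref{set_lmm}, its image in $\M$ is $\M^0_{g,k}(X,A;J)$, which is therefore compact. We define the reduced class by capping $[\wt\T/\G]$ with the Euler class of $\wt V\oplus W$ localized by $(\zeta,\sigma)$ and pushing forward. Near maps without ghosts of positive genus, $\wt V=V$ and $\zeta$ is linearly homotopic to $\xi$ through admissible sections. Since $\wt\T\to\T$ has degree one, the reduced and standard classes agree there.

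Any two admissible sections are linearly homotopic with a constant zero set. The proofs above apply unchanged with an extra parameter in $[0,1]$. The class is thus independent of the extensions of the bundles $Q_G$, and it is preserved by the homotopy that scales $\nu_2$ to zero in Subsection~\ref{chart_subs}. At the end of that homotopy, the blowups and the bundles $Q_G$ are pulled back from the first chart, and $(\zeta_1,\xi_2)$ is admissible if $\zeta_1$ is. Integration along the fibers now shows that the reduced class is independent of the chart.

\section{Proof of Theorem~\ref{diff_thm}}
\label{diff_sec}

\subsection{Summary}

Let $\cL_m=\cO(-\sum_{j>m}D_j)$ on $\T^m$. For $|\Ga|\le m$, define $\K^m_\Ga\in H^*(Z^m_\Ga/\G)$ in the same way as $\K_\Ga$, but with $\tau$ the Chern roots of $TX\otimes\cL_m$ and $a_e=c_1(N^m_e)$. Put
$$\Theta_m=\sum_{|\Ga|\le m}\frac1{|\Aut\,\Ga|}\,\iota_{\Ga*}\big(\K^m_\Ga\cap[\Ga]_m\big).$$
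This is a homology class on the preimage of $Z/\G$ in $\T^m/\G$. Only the one-vertex graph occurs in $\Theta_0$. Since admissible sections are positive, $\Theta_0$ pushes forward to the reduced class in $H_*(\M)$.

\begin{prp}
\label{step_prp}
The blowdown $p\colon\T^{m-1}\to\T^m$ satisfies $p_*\Theta_{m-1}=\Theta_m$.
\end{prp}

\begin{prp}
\label{split_prp}
Under the identification $Z^{m^*}_\Ga/\G=\M_\Ga$, the class $[\Ga]_{m^*}$ is $[\M_\Ga]^{\vir}$.
\end{prp}

The bundle $\cL_{m^*}$ is trivial and $c_1(N_e^{m^*})=-\psi_e-\psi_e'$. These two propositions therefore imply Theorem~\ref{diff_thm}.

\subsection{Proof of Proposition~\ref{step_prp}}

We need a topological form of the residual intersection formula of \cite[Chapter 9]{Fu}. Denote by $e(F,\zeta)$ the pullback of the Thom class of $F$ by a section $\zeta$.

\begin{lmm}
\label{res_lmm}
Let $\delta$ be a section of a complex line bundle $L$, with zero set $D$. Let $\varpi\colon\hat F\to F$ be a homomorphism of oriented bundles which is an orientation-preserving isomorphism off $D$. Suppose that near $D$ it has the form
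$$1\oplus\delta\colon F'\oplus(Q\otimes L^{-1})\to F'\oplus Q$$
with $Q$ complex. If $\zeta$ is a section of $\hat F$ and $\zeta'$ is its $F'$-component near $D$, then
$$e(F,\varpi\zeta)=e(\hat F,\zeta)+e(F',\zeta')\,e(L,\delta)\,\frac{e(Q)-e(Q\otimes L^{-1})}{c_1(L)}$$
in cohomology with supports in the zero set of $\varpi\zeta$.
\end{lmm}

\begin{proof}
The fraction stands for a polynomial in Chern classes. We can assume that $Q$ has rank $r>0$. By naturality, it is enough to treat the universal case. This is the double mapping cylinder formed from the total space $Y_1$ of the universal bundle $F'\oplus(Q\otimes L^{-1})\oplus L$ and the total space $Y_2$ of the universal bundle $F$, along $\{\delta\neq0\}\subset Y_1$. On the overlap, the cohomology with supports vanishes in degrees below the rank of $F$, by the Thom isomorphism. By Mayer-Vietoris, it is thus enough to check the identity on $Y_1$ and on $Y_2$.

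On $Y_2$ it is immediate. On $Y_1$, the Thom isomorphism allows us to drop $F'$. The complement of the support is then homotopy equivalent to $BU(r-1)$, which has no odd cohomology. We can therefore forget the supports, and the identity becomes a tautology.
\end{proof}

Fix $\Ga'$ with $|\Ga'|<m$. Let $S\subset Y^m_{\Ga'}$ be the preimage of the center of the blowup. Its points are pairs $(x,G')$ with $G'\subsetneq G$, where $G=G_x$ has size $m$. Its normal bundle is
$$N=\bigoplus_{e\in\partial G-\partial G'}N^m_e.$$
This bundle is nonzero: since $G'$ is a ghost subcurve, each connected component of the closure of $G-G'$ contains a node of $\partial G$. The space $Y^{m-1}_{\Ga'}$ is the blowup along $S$, with exceptional divisor $D=\bP N$.

Apply Lemma~\ref{ext_lmm} on $Y^m_{\Ga'}$, including $Q_G$ over $S$ among the subbundles, and pull the extensions back to $Y^{m-1}_{\Ga'}$. Near $S$,
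$$V^m_{\Ga'}=F'\oplus Q,\qquad Q=(Q_G\ominus Q_{G'})\otimes\cL_m,$$
and $V^{m-1}_{\Ga'}$ is obtained by replacing $Q$ with $Q(-D)$. On $S$, the bundle $F'$ is given by the construction \eqref{twist_e} for the graph $\Ga$ of $G$. A positive section of $V^{m-1}_{\Ga'}$ maps to a positive section of $p^*V^m_{\Ga'}$, and its $F'$-component is positive on $D$. Let $[S]$ be the class defined by $F'\oplus W$ on $S$.

The class $\K^{m-1}_{\Ga'}$ is obtained from $\K^m_{\Ga'}$ by twisting with $\cO(-D)$ the bundle $\cL_m$ and, along each component of $D$, the bundles $N_e^m$ with $e\in\partial G\cap\partial G'$. On $S$, let $\K(w)$ be the result of adding $w$ to the corresponding variables in $\K^m_{\Ga'}$. Write $e_w$ for the Euler class with $w$ added to all Chern roots, and put $P(w)=e_w(Q)\K(w)$.

We apply Lemma~\ref{res_lmm}, carrying $(W,\sigma)$ along with $F'$. It shows that $\K^{m-1}_{\Ga'}\cap[\Ga']_{m-1}$ differs from the class defined by $p^*\K^m_{\Ga'}$ and $p^*V^m_{\Ga'}$ by a class on $D$. This class is the pullback of $[S]$ capped with
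$$-\frac{P(w)-P(0)}{w}\qquad\hbox{at}\quad w=c_1\big(\cO_{\bP N}(1)\big).$$
The push-forward to $S$ of a polynomial $F(w)$ in this Chern class is the coefficient of $w^{-1}$ in $F(w)/e_w(N)$. Since $N\neq0$, the term $P(0)$ does not contribute. Thus,
\begin{equation}\label{step_e}
p_*\big(\K^{m-1}_{\Ga'}\cap[\Ga']_{m-1}\big)-\K^m_{\Ga'}\cap[\Ga']_m
=-\bigg[\frac{e_w(Q)\K(w)}{e_w(N)}\bigg]_{w^0}\cap[S].
\end{equation}

We now sum \eqref{step_e} over $\Ga'$, with the weights $1/|\Aut\,\Ga'|$, and collect the terms lying over $Y^m_\Ga/\Aut\,\Ga$ for a graph $\Ga$ of size $m$. A ghost subcurve $G'\subset G$ determines a graph $\gamma_v$ as in \eqref{Phi_e} for each ghost vertex $v$ of $\Ga$. All collections $(\gamma_v)$ occur, except for the one with $G'=G$. By (B1), the map from $Y^m_\Ga$ to $\prod_v\cM_{g_v,I_v\sqcup M_v}$ is transverse to the boundary strata. So $[S]$ is the Gysin pullback of $[\Ga]_m$ by $\prod_v\iota_{\gamma_v}$.

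The kernel of $H^1(G;\cO)\to H^1(G';\cO)$ is filtered by the dual Hodge bundles of the outer vertices and by trivial bundles of ranks $b_1(\gamma_v)$. By \eqref{Q_e}, the fraction in \eqref{step_e} is therefore the product over $v$ of the integrands in \eqref{Phi_e}. The collected terms thus add up to $[\Ga]_m/|\Aut\,\Ga|$ capped with
$$-\bigg[\prod_v\Phi_{g_v,I_v,M_v}(w)-\prod_v\K_{g_v,I_v,M_v}(\tau+w;a+w)\bigg]_{w^0}.$$
By \eqref{decay_e}, this class is $\K^m_\Ga$. We have obtained exactly the terms of $\Theta_m$ with $|\Ga|=m$, which proves the proposition.

\subsection{Proof of Proposition~\ref{split_prp}}

The space $Y^{m^*}_\Ga$ is a chart, in the sense of Subsection~\ref{chart_subs}, for maps from curves decomposed according to $\Ga$; its base is versal among such curves. The class $[\Ga]_{m^*}$ is defined by $\sigma$ and the projection of $\xi$ to $Q_G^\perp$. The comparison procedure of Subsection~\ref{chart_subs} preserves this class, because $Q_G$ varies continuously as $\nu_2$ is scaled and ends up inside $V_1$. We may thus compute in any such chart.

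For each effective vertex $v$, take a chart $\T_v$ for its moduli space, with $V_v$ so large that the evaluation map at the special points is a fiberwise submersion. For each ghost vertex, take $B_v=\cM_{g_v,I_v\sqcup M_v}$, the trivial group, $W_v=0$, and a perturbation mapping onto $H^1$ at all constant maps. The fiber product of these charts over the edges is a chart for $\M_\Ga$. In it, $Q_G$ is the sum of subbundles $Q_v\subset V_v$ over the ghost vertices.

Extend $Q_v$ over $\T_v$ by using the constant map to the image of one chosen node. At a constant map, the vertical tangent space of $\T_v$ consists of the pairs $(\dot u,\dot\xi)$ with $\bar\partial\dot u+\nu(\dot\xi)=0$. The map $(\dot u,\dot\xi)\mapsto\dot\xi$ has image $Q_v^\perp$, and its kernel consists of the constants. Hence the projection of $\xi_v$ to $Q_v^\perp$ is fiberwise transverse to zero, and its zero set is $\cM_{g_v,I_v\sqcup M_v}\times X$. The operator here is complex-linear, so this zero set receives its usual orientation.

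After cutting down by these sections, we are left with the transverse fiber product of the charts of the effective vertices and the spaces $\cM_{g_v,I_v\sqcup M_v}\times X$. Its class is $[\M_\Ga]^{\vir}$.

\section{Proof of Theorem~\ref{low_thm} and Examples}
\label{low_sec}

Put $a_i=z_i-\psi_i$, and let $K_{h,I,M}(\tau;z)$ be the integral of $\K_{h,I,M}$ over $\cM_{h,I\sqcup M}$. Only these polynomials enter Theorem~\ref{diff_thm} for primary insertions, with $z_e=-\psi_e'$. The integral of \eqref{Phi_e} also involves only these polynomials. They vanish for $h=0$ and are homogeneous of degree
\begin{equation}\label{deg_e}
(n-3)h+3-2|I|-|M|.
\end{equation}

\subsection{Dimensions at Most Six}

If $n=1$, then \eqref{deg_e} is negative for all $h\ge1$. If $n=2$, it is nonnegative only for $h=|I|=1$ and $M=\emptyset$, and it is then zero. Every correction term is thus a primary invariant with an insertion of $1$, and vanishes by the string equation. This proves the first claim of Theorem~\ref{low_thm}.

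For $n=3$, we need the following consequence of the computations in \cite{FP,P}.

\begin{lmm}
\label{hodge_lmm}
$\displaystyle F(a,b)\equiv1+\sum_{h\ge1}q^{2h}\int_{\cM_{h,1}}\frac{\Lambda_h(1)\Lambda_h(a)\Lambda_h(b)}{1-\psi_1}=\sS(q)^{a+b}$.
\end{lmm}

\begin{proof}
Let $L$ be $\cO$ or $\cO(-1)$ on $\bP^1$. On $\M_{h,0}(\bP^1,1)$, the bundle with fibers $H^1(\Si;u^*(L\oplus\cO))$ has rank $2h$, which is the virtual dimension. The integral of its Euler class does not depend on the torus weights. By virtual localization, $F(a,b)F(-a,-b)$ and $F(a,b)F(-a-1,-b)$ are therefore independent of $a$ and $b$. So is $F(a+1,b)/F(a,b)$. The coefficients of $\log F$ are symmetric polynomials in $a$ and $b$, and thus $\log F$ is an affine function of $a+b$. Mumford's relation $\Lambda_h(1)\Lambda_h(-1)=(-1)^h$ and \cite[Theorem 2]{FP} give $F(-1,b)=\sS(q)^{b-1}$. This determines the affine function.
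\end{proof}

Let $n=3$. By \eqref{deg_e}, only $|I|=1$ and $|M|\le1$ occur. There are thus $\alpha,\beta,\kappa\in x\Q[[x]]$ such that
$$\sum_hx^hK_{h,\{1\},\emptyset}=-\alpha z+b,\qquad b=\beta(\tau_1+\tau_2+\tau_3),
\qquad \sum_hx^hK_{h,\{1\},\{2\}}=\kappa.$$
Each contributing ghost graph has one effective vertex. An unmarked ghost inserts $\alpha\psi+\beta c_1(TX)$ at this vertex, and a marked ghost replaces $\mu_l$ by $\kappa\mu_l$. Put $c=\lr{c_1(TX),A}$. We apply Theorem~\ref{diff_thm}, then the dilaton equation, and then the divisor equation. The result is
\begin{equation}\label{sum_e}
\sum_gx^g\,\GW^{0;X}_{g,k}(A;\mu)=e^{c\beta/(1-\alpha)}\Big(\frac{1+\kappa}{1-\alpha}\Big)^k
\sum_gx^g(1-\alpha)^{2-2g}\,\GW^X_{g,k}(A;\mu).
\end{equation}

It remains to find $\alpha$, $\beta$, and $\kappa$ from \eqref{decay_e}. If $|I|=1$, every graph in \eqref{Phi_e}, other than the single ghost vertex, has exactly one outer vertex. For $M=\emptyset$, these graphs contribute
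$$\Xi=\sum_{h,m}\frac{x^h}{m!}\int_{\cM_{h,1+m}}\frac{\prod_l\Lambda_h(\tau_l)}{z-\psi_0}\prod_{i=1}^m(\alpha\psi_i+b),$$
with $w$ added to $z$ and to all $\tau_l$. The sum is over the stable range. Put
$$q^2=\frac{x}{(1-\alpha)^2},\qquad Y=\frac{b}{(1-\alpha)z},\qquad
\mathcal F=1+\sum_{h\ge1}q^{2h}\int_{\cM_{h,1}}\frac{\prod_l\Lambda_h(\tau_l)}{z(z-\psi_1)}.$$
The dilaton and string equations give $\Xi=(1-\alpha)z(e^Y\mathcal F-1)-b$. The generating series of the integrals of $\Phi_{h,\{1\},\emptyset}$ and $\Phi_{h,\{1\},\{2\}}$ are therefore the shifts by $w$ of
\begin{align}
-\alpha z+b+\Xi&=z\big((1-\alpha)e^Y\mathcal F-1\big),\label{rec1_e}\\
\kappa+(1+\kappa)\partial_b\Xi&=(1+\kappa)e^Y\mathcal F-1.\label{rec2_e}
\end{align}

Set $\tau_1=z$ and $y=(\tau_2+\tau_3)/z$. By Lemma~\ref{hodge_lmm},
$$e^Y\mathcal F=e^{(1+y)\beta/(1-\alpha)}\,\sS(q)^y.$$
After the shift, $y-2=(\tau_2+\tau_3-2z)/(z+w)$. Since \eqref{rec1_e} becomes $O(w^{-1})$, the function $(1-\alpha)e^Y\mathcal F-1$ vanishes to second order at $y=2$. Hence
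$$e^{\beta/(1-\alpha)}=\sS(q)^{-1},\qquad1-\alpha=\sS(q),\qquad x=q^2\sS(q)^2.$$
Since \eqref{rec2_e} also becomes $O(w^{-1})$, we have $1+\kappa=1-\alpha$. Substituting into \eqref{sum_e} gives
$$\sum_gq^{2g}\sS(q)^{2g}\,\GW^{0;X}_{g,k}(A;\mu)=\sS(q)^{2-c}\sum_gq^{2g}\,\GW^X_{g,k}(A;\mu).$$
This completes the proof of Theorem~\ref{low_thm}.

\subsection{Genus One}
\label{g1_subs}

Let $P(y)=\prod_l(\tau_l+y)=P_0+P_1y+\ldots$, and let $[\,\cdot\,]_{y^{-1}}$ denote the coefficient of $y^{-1}$ in the expansion at $y=\infty$.

\begin{prp}
\label{g1_prp}
If $r=|I|$ and $s=|M|$, then
$$K_{1,I,M}=-\frac{(-1)^{r+s}r^s(r-1)!}{24}\bigg[\frac{P(y)}{y^{r+s+1}\prod_{i\in I}(y+z_i)}\bigg]_{y^{-1}}.$$
\end{prp}

The bracket is the part of degree $n-2r-s$ of $c(TX)/\prod_i(1-\psi_i')$. For $g=1$ and primary insertions, Theorem~\ref{diff_thm} is therefore the formula of \cite[Theorem 1A]{Z3}.

\begin{proof}
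It is enough to check that these polynomials satisfy the integral of \eqref{decay_e}. Take variables $\epsilon_i$ with $\epsilon_i^2=0$, and put
$$\epsilon_M=\sum_{i\in M}\epsilon_i,\qquad t(\psi)=\epsilon_M+\sum_{i\in I}\frac{\epsilon_i}{z_i-\psi}.$$
Let $\llrr{\ldots}_h$ be the genus-$h$ correlators of a point with arbitrarily many insertions of $t$. Put $v=\llrr{1,1}_0$ and $v'=\llrr{1,1,1}_0$. We use the standard identities \cite{DW,Gi}
\begin{gather*}
\mathcal J(y)\equiv y+t(-y)+\Big\langle\!\Big\langle\frac1{y-\psi}\Big\rangle\!\Big\rangle_0=y\,e^{v/y}\Big(\frac1{v'}+O(y)\Big)\quad\hbox{at}~y=0,\\
\llrr{\,}_1=\frac{\log v'}{24},\qquad\llrr{\lambda_1}_1=\frac v{24}.
\end{gather*}
We take the coefficient of $\prod_{i\in I\sqcup M}\epsilon_i$ throughout.

The graph with one outer vertex and no ghost contributes $(P_0\log v'-P_1v)/24$. Every other contributing graph has one ghost vertex, of genus one, with rational outer vertices each attached by one edge. With the proposed values of $K$, these graphs add up to
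$$\frac1{24}\bigg[\frac{P(y)}y\log\frac{e^{-\epsilon_M/y}\mathcal J(y)}y\bigg]_{y^{-1}}.$$
The factor $e^{-\epsilon_M/y}$ can be dropped, because $I\neq\emptyset$. The bracket is the sum of the residues at $y=0$ and at $y=-z_i$. The residue at $0$ is $P_1v-P_0\log v'$, and it cancels the first graph. The pole at $-z_i$ is simple. Its residue is a sum of products of $P(-z_i)$, factors $(z_j-z_i)^{-1}$, and nonconstant monomials in the $1/z_j$. Adding $w$ to all $\tau_l$ and $z_j$ leaves the first two kinds of factors unchanged. The residue thus becomes $O(w^{-1})$.
\end{proof}

\subsection{Genus-Three Quintics}
\label{P3_subs}

The space of degree-five maps from smooth genus-three curves to $\bP^3$ is regular, of complex dimension $20$. Let $N$ be the number of such maps meeting $20$ general lines.

\begin{prp}
\label{P3_prp}
The reduced genus-three degree-five invariant of $\bP^3$ with $20$ line insertions is strictly greater than $N$.
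\end{prp}

\begin{proof}
Irreducible curves of degree $d\le5$ and geometric genus $h\le3$ move in families of dimension at most $4d$ if $d>2h-2$. The only other case is that of smooth plane quartics, which move in dimension $17$. Requiring two components to meet lowers the dimension. The image of a genus-three degree-five stable map meeting $20$ general lines is therefore a general member of one of the following $20$-dimensional families: irreducible quintics of geometric genus $h\le3$, or unions $C\cup L$ of a smooth plane quartic and a line meeting it at a point $p$.

If $h\le2$, the general quintic is smooth. The map then has a ghost of positive genus attached at a single immersed point, and is excluded by Theorem~\ref{main_thm}(2). The quintics with $h=3$ contribute $N$.

The normal bundle of a general $C\cup L$ restricts to $\cO(1)\oplus\cO(2)$ on $L$. On $C$, it restricts to an extension of $\cO_C(1)(p)$ by $\cO_C(4)$, and $\cO_C(1)$ is the canonical bundle. The normal bundle thus has no $H^1$. These maps are regular and have no ghosts, so each contributes $+1$ by Theorem~\ref{main_thm}(3). Their number is positive, because incidence to a line is an ample divisor on the Chow variety.
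\end{proof}

The relations in Theorem~\ref{low_thm} determine the reduced invariants from the standard ones. By Proposition~\ref{P3_prp}, they cannot all hold for $g\le3$ and degree five if the reduced classes of $\bP^3$ are replaced by the fundamental classes of the closures of the loci of maps from smooth curves. The latter are the reduced classes of \cite{CMMP} for this target. Thus, the conjecture for Fano threefolds stated in the introduction of \cite{CMMP} fails for $\bP^3$.

\end{document}
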